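\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{mathptmx,microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{ilp}{Inhomogeneous Littlewood Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\cO{\mathcal{O}}
\newcommand\be{\mathbf{e}}
\newcommand\br{\mathbf{r}}
\newcommand\bv{\mathbf{v}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bzero{\mathbf{0}}
\newcommand\gap{\operatorname{gap}}
\newcommand\SL{\operatorname{SL}}

\begin{document}

\title{Deep targets, rabbit jumps, and the inhomogeneous Littlewood problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Shapira proved that almost every pair $(\alpha,\beta)$ of real numbers satisfies
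$\liminf_{|q|\to\infty} |q|\,\|q\alpha-\gamma\|\,\|q\beta-\delta\|=0$ for all
$\gamma,\delta\in\RR$. The \emph{inhomogeneous Littlewood problem} asks whether this holds
whenever $1,\alpha,\beta$ are linearly independent over~$\QQ$. We show that it does not.
In every dimension, and for every target without an integer coordinate, there is a
counterexample with algebraically independent coordinates. We also give an explicit pair,
determine the largest constant that a counterexample can approach, and show that the
counterexamples have positive Hausdorff dimension. A normalization of the target adapts the jumps between
lattice points that Beck and Schymura used to connect zonotopes with the lonely rabbit
problem.
\end{abstract}

\maketitle

% ####################
\section{Introduction}
% ####################

We study how well the integer multiples of a real vector approximate a given target when
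the error is measured by a product. Throughout, $\|\cdot\|$ is the distance to the nearest
integer, and $\alpha\in\RR^d$ is \emph{totally irrational} if $1,\alpha_1,\dots,\alpha_d$
are linearly independent over~$\QQ$.

Littlewood's conjecture states that $\liminf_{q\to\infty} q\,\|q\alpha_1\|\,\|q\alpha_2\|=0$
for every $\alpha\in\RR^2$. It is open, but Einsiedler, Katok \& Lindenstrauss~\cite{ekl}
proved that the exceptions form a set of Hausdorff dimension zero. Our subject is the
following inhomogeneous counterpart; see~\cite[Section~1.4]{moshchevitin} and the
survey~\cite{bugeaud}.

\begin{ilp}
Let $\alpha\in\RR^2$ be totally irrational. Is it true that
\begin{equation}\label{eqn:cassels}
\liminf_{|q|\to\infty}\ |q|\,\|q\alpha_1-\gamma_1\|\,\|q\alpha_2-\gamma_2\|=0
\qquad\text{for all }\gamma\in\RR^2\,?
\end{equation}
\end{ilp}

Cassels asked in the 1950s whether even one vector satisfies~\eqref{eqn:cassels}.
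Shapira~\cite{shapira} showed that almost all vectors do, as do all $\alpha$ for which
$1,\alpha_1,\alpha_2$ span a totally real cubic field. Gorodnik \&
Vishe~\cite{gorodnikvishe} later obtained a rate for almost all~$\alpha$. Shapira also
showed that~\eqref{eqn:cassels} fails when $\alpha$ is not totally irrational, a fact that
can be traced to Khintchine (see~\cite{moshchevitin}). The problem is thus whether a
rational relation is the only obstruction. The closest earlier result that we know is the
following.

\begin{theorem}[{Moshchevitin, see~\cite[Section~1.4]{moshchevitin}}]\label{thm:moshchevitin}
Let $\psi$ be a positive function that increases to infinity and satisfies
$\sup_{x\geq1}\psi(wx)/\psi(x)<\infty$ for every $w\geq1$. Then there are a totally
irrational $\alpha\in\RR^2$ and a $\gamma\in\RR^2$ with
\[
\inf_{q\geq1}\ q\,\psi(q)\,\|q\alpha_1-\gamma_1\|\,\|q\alpha_2-\gamma_2\|>0 .
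\]
\end{theorem}

Moshchevitin lists it as an open problem whether $\psi$ can be taken constant. Our main
result shows that it can, and that the target may be prescribed. For
$\alpha,\gamma\in\RR^d$ we define the \emph{multiplicative gap}
\[
\gap(\alpha,\gamma):=\inf_{q\in\ZZ\setminus\{0\}}\ |q|\prod_{i=1}^d\|q\alpha_i-\gamma_i\| .
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $\gamma\in(\RR\setminus\ZZ)^d$. Then there is a vector $\alpha\in\RR^d$
whose coordinates are algebraically independent over~$\QQ$ and which satisfies
\[
\gap(\alpha,\gamma)\ \geq\ 2^{-d-2}\prod_{i=1}^d\|\gamma_i\| .
\]
Moreover, the vectors $\alpha$ with algebraically independent coordinates and$\gap(\alpha,\gamma)>0$ are dense in~$\RR^d$.
\end{theorem}

So the inhomogeneous Littlewood problem has a negative answer. Up to the factor $2^{-d-2}$,
the vector in Theorem~\ref{thm:main} avoids the target as well as $\alpha=\bzero$ does.
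Some hypothesis on $\gamma$ is to be expected, because for $d=2$ a vector with
$\gap(\alpha,\bzero)>0$ would disprove Littlewood's conjecture. Our problem should not be
confused with the \emph{uniform} Littlewood conjecture, a homogeneous statement of
Dirichlet type that was refuted by Schleischitz~\cite{schleischitz}.

If the target may depend on $\alpha$, we obtain more precise information.

\begin{theorem}\label{thm:precise}
Let $d\geq2$.
\begin{enumerate}[(i)]
\item The vector $(\alpha_1,\alpha_2)$ given by
\[
\alpha_1=2^{-3}+2^{-27}+2^{-243}+\cdots=\sum_{j\text{ odd}}2^{-3^j},\qquad
\alpha_2=2^{-9}+2^{-81}+\cdots=\sum_{j\geq2\text{ even}}2^{-3^j}
\]
is totally irrational, and for all $q\in\ZZ$
\[
\left|q+\tfrac12\right|\,\left\|q\alpha_1-\tfrac{1-\alpha_1}{2}\right\|\,
\left\|q\alpha_2-\tfrac{1-\alpha_2}{2}\right\|\ \geq\ \tfrac1{16}\,.
\]
\item The supremum of $\liminf_{|q|\to\infty}|q|\prod_{i=1}^d\|q\alpha_i-\gamma_i\|$, taken
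over all $\alpha\in\RR^d$ with algebraically independent coordinates and all
$\gamma\in\RR^d$ with $\gamma_1\notin\ZZ+\alpha_1\ZZ$, equals $2^{-d-1}$.
\item In every nonempty open subset of $\RR^d$, the totally irrational vectors $\alpha$
that satisfy $\gap(\alpha,\gamma)>0$ for some $\gamma$ form a set of Hausdorff dimension at
least~$\frac16$.
\end{enumerate}
\end{theorem}

Part~(iii) contrasts with the homogeneous result of~\cite{ekl}. Part~(ii) comes from a
statement about arbitrary systems of linear forms (Theorem~\ref{thm:forms}), which also
settles the dual form of the problem.

Our normalization of the target is taken from the work of Beck \& Schymura~\cite{beckschymura} on lattice
zonotopes. They read the distance of a lattice point from the center of a lattice
parallelepiped as an inhomogeneous approximation problem, the \emph{lonely rabbit problem}
of Wills~\cite{wills}. Following an approach of Pikhurko~\cite{pikhurko}, they trade a badly
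placed point for a better one by a \emph{jump}: multiply by a suitable integer and reduce
modulo the generators. One such jump moves the target deep into the
unit cube. In our main step, a translation by a period, which we also call a jump,
turns a good approximation by a slightly perturbed rational vector into
an almost equally good approximation by the unperturbed vector. Since the second jump loses
arbitrarily little, we can perturb infinitely often, and no function $\psi$ is needed. In
dimension one, the perturbation in Section~\ref{sect:centers} is the classical folding of
continued fractions~\cite{poortenshallit}.

Section~\ref{sect:gap} contains two preparatory facts. In Section~\ref{sect:centers} we
treat the centers of lattice parallelepipeds, where the jump is simplest, and prove the
first two parts of Theorem~\ref{thm:precise}. Section~\ref{sect:targets} passes to arbitrary
targets and proves Theorem~\ref{thm:main}. Section~\ref{sect:dimension} deals with
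Hausdorff dimension and with diagonal orbits, and Section~\ref{sect:outlook} lists what
remains open.

% ####################
\section{The Multiplicative Gap and Limits of Shears}
\label{sect:gap}
% ####################

We first record how the gap behaves when the target jumps.

\begin{proposition}\label{prop:scaling}
Let $\beta,\gamma\in\RR^d$, let $\br\in\ZZ^d$, and let $J_1,\dots,J_d$ be positive integers.
Put $\alpha_i=(\beta_i+r_i)/J_i$ and $\gamma_i'=J_i\gamma_i$. Then
\[
\gap(\alpha,\gamma)\ \geq\ \frac{\gap(\beta,\gamma')}{J_1\cdots J_d}\,.
\]
\end{proposition}

\begin{proof}
We have $\|q\beta_i-\gamma_i'\|=\|J_i(q\alpha_i-\gamma_i)\|\leq J_i\|q\alpha_i-\gamma_i\|$
for every $q\in\ZZ$.
\end{proof}

We call a target $\gamma$ \emph{deep} if $\|\gamma_i\|\geq\frac13$ for all~$i$. The lonely
rabbit theorem for a single rabbit~\cite{wills,beckschymura} says that every non-integer has
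a multiple at distance at least $\frac13$ from~$\ZZ$. We also need the length of the jump.
For $t\notin\ZZ$, the integer $J=\lceil 1/(3\|t\|)\rceil$ satisfies
$\frac13\leq J\|t\|\leq\frac23$, and hence
\begin{equation}\label{eqn:rabbit}
\|Jt\|\geq\frac13\qquad\text{and}\qquad J\leq\frac{2}{3\|t\|}\,.
\end{equation}

All our examples are infinite products of shears. For distinct $i,k\in\{1,\dots,n\}$, let
$u_{ik}(t)\in\SL_n(\RR)$ be the matrix that adds $t$ times the $k$th coordinate to the
$i$th. Given pairs $(i_j,k_j)$ and positive integers $M_j$ with $M_{j+1}\geq2M_j$, we put
\begin{equation}\label{eqn:product}
g_0:=I,\qquad g_j:=u_{i_jk_j}(1/M_j)\,g_{j-1}\quad(j\geq1).
\end{equation}
The matrices $g_j$ converge to some $g\in\SL_n(\RR)$, and the entries of $g-g_j$ are
$O(1/M_{j+1})$. The next statement is a variant of the usual independence argument for
Liouville numbers (compare~\cite{adams}).

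\begin{proposition}\label{prop:independence}
Suppose that, for all $j\geq1$, there is an integer $Q_j\geq2$ such that $Q_jg_j$ is
integral and $M_{j+1}\geq Q_j^{\,j}$. Let $G$ be the group generated by all $u_{ik}(t)$,
where $t\in\RR$ and $(i,k)$ occurs infinitely often among the $(i_j,k_j)$. Then every
rational polynomial in the matrix entries that vanishes at $g$ vanishes on~$Gg$.
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the set of rational polynomials that vanish at~$g$, and let
$P\in\mathcal I$ have integer coefficients and degree at most~$D$. Then
$P(g_j)\in Q_j^{-D}\ZZ$ and $P(g_j)=O(Q_j^{-j})$, so $P(g_j)=0$ for all large~$j$.

Let $(i,k)$ occur infinitely often, and define the polynomial
$\partial P(h):=\frac{d}{dt}P(u_{ik}(t)h)\big|_{t=0}$. For infinitely many $j$, the function
$t\mapsto P(u_{ik}(t)g_j)$ vanishes at $0$ and at $1/M_{j+1}$. By Rolle's theorem,
$\partial P(u_{ik}(t_j)g_j)=0$ for some $t_j$ between these two values. In the limit we get
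$\partial P(g)=0$. Hence $\partial\mathcal I\subseteq\mathcal I$. By the finite Taylor
expansion
\[
P(u_{ik}(t)h)=\sum_{r\geq0}\frac{t^r}{r!}\,\partial^rP(h),
\]
the real zero set of $\mathcal I$ is stable under left multiplication by $u_{ik}(t)$. It
contains $g$, so it contains~$Gg$.
\end{proof}

Suppose now that $n=m+d$ and that $k_j\leq m<i_j$ for all~$j$. Then
\begin{equation}\label{eqn:block}
g_j=\begin{pmatrix}I_m&0\\ \Theta_j&I_d\end{pmatrix},
\end{equation}
where the $d\times m$ matrix $\Theta_j$ arises from $\Theta_{j-1}$ by adding $1/M_j$ to one
entry. If each entry is changed infinitely often, then $Gg$ consists of all real matrices
of this block form, and we obtain the following.

\begin{corollary}\label{cor:independence}
In the situation of~\eqref{eqn:block} and under the hypothesis of
Proposition~\ref{prop:independence}, suppose that each entry is changed infinitely often.
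Then the entries of $\Theta=\lim\Theta_j$ are algebraically independent over~$\QQ$.
\end{corollary}

% ####################
\section{Centers of Lattice Parallelepipeds}
\label{sect:centers}
% ####################

Let $\cO:=(1+2\ZZ)^n$ be the set of vectors with odd coordinates. For $g\in\SL_n(\RR)$, we
write
\[
N(g):=\inf_{\bv\in\cO}\ \prod_{i=1}^n\left|(g\bv)_i\right| .
\]
The set $\frac12 g\cO$ consists of the centers of the lattice translates of the
parallelepiped $g[0,1]^n$. Thus $2^{-n}N(g)$ measures, by the product of the coordinates,
how far the center of this parallelepiped is from the lattice $g\ZZ^n$. Clearly $N(I)=1$.
As an infimum of continuous functions, $N$ satisfies $N(g)\geq\limsup N(g_j)$ whenever
$g_j\to g$.

\begin{proposition}\label{prop:shear}
Let $g\in\SL_n(\QQ)$, and let $Q$ be a positive integer such that $Qg$ and $Qg^{-1}$ are
integral. If $M=2aQ^2$ for a positive integer $a$, then for all $i\neq k$
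\[
N\big(u_{ik}(1/M)\,g\big)\ \geq\ \Big(1-\frac1a\Big)N(g).
\]
\end{proposition}

\begin{proof}
We may assume that $\nu:=N(g)>0$. The set $\Gamma:=g\cO$ lies in $\frac1Q\ZZ^n$. It is
invariant under translation by $2Q\be_k=g(2Qg^{-1}\be_k)$.

Fix a point of $\Gamma$. Let $x$ be its $k$th coordinate, $y$ its $i$th coordinate, and $z$
the product of the absolute values of the other coordinates. Since $y\neq0$, we have
$|y|\geq1/Q$. Reducing $x$ modulo $2Q$ into $[-Q,Q]$ shows that $|y|z\geq\nu/Q$.

We now jump from $x$ to $x':=x+My$. Since $My\in2Q\ZZ$, replacing $x$ by $x'$ gives another
point of~$\Gamma$. Let $s$ be the smaller and $t$ the larger of $|x|$ and $|x'|$. Then
\[
s|y|z\geq\nu\qquad\text{and}\qquad s+t\geq M|y| .
\]
The product that belongs to the sheared point is $|x|\,|y+x/M|\,z=stz/M$. If $s\geq2Q$, it
is at least $s|y|z/2\geq\nu$. If $s<2Q$, then
\[
\frac tM\ \geq\ |y|-\frac{2Q}{M}\ \geq\ \Big(1-\frac{2Q^2}{M}\Big)|y|=\Big(1-\frac1a\Big)|y| ,
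\]
and so $stz/M\geq(1-\frac1a)\nu$.
\end{proof}

\begin{theorem}\label{thm:forms}
Let $0<\varepsilon<1$.
\begin{enumerate}[(i)]
\item For all $d,m\geq1$ there is a real $d\times m$ matrix $\Theta$ with algebraically
independent entries such that
\[
\prod_{k=1}^m|x_k|\ \prod_{i=1}^d\left|(\Theta\bx+\by)_i\right|\ \geq\ 1-\varepsilon
\]
for all $\bx\in\ZZ^m$ and $\by\in\ZZ^d$ with odd coordinates.
\item For all $n\geq2$ there is a $g\in\SL_n(\RR)$ with $N(g)\geq1-\varepsilon$ such that
every rational polynomial that vanishes at $g$ vanishes on $\SL_n(\RR)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use~\eqref{eqn:product}. In~(i) we let $n=m+d$ and run cyclically through the pairs with
$k\leq m<i$. In~(ii) we run cyclically through all pairs with $i\neq k$. Put $Q_0=1$, and for
$j\geq1$ choose
\[
M_j=2a_jQ_{j-1}^2,\qquad Q_j=M_jQ_{j-1},
\]
where the integer $a_j\geq2^j/\varepsilon$ is so large that $M_j\geq Q_{j-1}^{\,j}$. By
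induction, $Q_jg_j$ and $Q_jg_j^{-1}$ are integral. Proposition~\ref{prop:shear} gives
$N(g_j)\geq\prod_{l\leq j}(1-1/a_l)\geq1-\varepsilon$, and hence $N(g)\geq1-\varepsilon$.
Now~(i) follows from Corollary~\ref{cor:independence}. Part~(ii) follows from
Proposition~\ref{prop:independence}, because the shears generate $\SL_n(\RR)$.
\end{proof}

The bound $1-\varepsilon$ in~(i) cannot be replaced by a number larger than $1$, as one sees
from $\bx=(1,\dots,1)$. For $d=1$, $m=2$, and $\Theta=(\alpha_1,\alpha_2)$, part~(i) says
that
\[
\left|q_1+\tfrac12\right|\,\left|q_2+\tfrac12\right|\,
\left\|q_1\alpha_1+q_2\alpha_2-\tfrac{1-\alpha_1-\alpha_2}{2}\right\|\ \geq\ \frac{1-\varepsilon}{8}
\qquad\text{for all }q_1,q_2\in\ZZ .
\]
So the dual form of the problem has a negative answer, too.

For the rest of this section let $m=1$. Write $g_\alpha$ for the matrix of the
form~\eqref{eqn:block} whose lower left block is the column $\alpha\in\RR^d$, and put
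$\gamma^\alpha_i:=(1-\alpha_i)/2$. From
$\alpha_i(2q+1)+2p-1=2(q\alpha_i+p-\gamma^\alpha_i)$ we get
\begin{equation}\label{eqn:dictionary}
\inf_{q\in\ZZ}\ \left|q+\tfrac12\right|\prod_{i=1}^d\|q\alpha_i-\gamma^\alpha_i\|
=2^{-d-1}N(g_\alpha).
\end{equation}
In particular, $N(g_\alpha)>0$ implies $\gap(\alpha,\gamma^\alpha)>0$. If we only ask for
total irrationality, then the $M_j$ may grow more slowly.

\begin{corollary}\label{cor:series}
Let $M_0=1$ and $M_j=2a_jM_{j-1}^2$ with positive integers $a_j$, and define
$\alpha\in\RR^d$ by
\[
\alpha_i=\sum_{j\geq1,\ j\equiv i\bmod d}\frac1{M_j}\,.
\]
Then $\alpha$ is totally irrational and $N(g_\alpha)\geq\prod_{j\geq1}(1-1/a_j)$.
\end{corollary}

\begin{proof}
Let $\alpha^{(j)}$ be the vector formed from the terms with index at most~$j$. Since
$M_j\alpha^{(j)}$ is integral, Proposition~\ref{prop:shear} applies to $g_{\alpha^{(j)}}$ with
$Q=M_j$. This gives the bound on $N(g_\alpha)$.

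Suppose that $c_0+\sum_ic_i\alpha_i=0$ with integers $c_0,\dots,c_d$. Then
$c_0+\sum_ic_i\alpha^{(j)}_i$ lies in $M_j^{-1}\ZZ$ and is $O(1/M_{j+1})$. As
$M_{j+1}/M_j\to\infty$, it vanishes for all large~$j$. Subtracting consecutive relations
gives $c_1=\dots=c_d=0$, and then $c_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}\,(i) and~(ii)]
For~(i), we take $d=2$ and $M_j=2^{3^j}$ for $j\geq1$ in Corollary~\ref{cor:series}. Then
$a_1=4$, and $a_j=2^{3^{j-1}-1}$ for $j\geq2$. So $a_2=4$, $a_3=2^8$, $a_4=2^{26}$, and
\[
N(g_\alpha)\ \geq\ \big(\tfrac34\big)^2\big(1-2^{-7}\big)\ >\ \tfrac12 .
\]
The claim follows from~\eqref{eqn:dictionary}.

For~(ii), Theorem~\ref{thm:forms}\,(i) and~\eqref{eqn:dictionary} show that the supremum is
at least $2^{-d-1}$; note that $\gamma_1^\alpha\notin\ZZ+\alpha_1\ZZ$ for irrational
$\alpha_1$. For the converse we use a theorem of Minkowski~\cite[Chapter~III]{cassels}: if
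$\alpha_1$ is irrational and $\gamma_1\notin\ZZ+\alpha_1\ZZ$, then
$|q|\,\|q\alpha_1-\gamma_1\|<\frac14$ for infinitely many integers~$q$. Each of the other
$d-1$ factors is at most~$\frac12$.
\end{proof}

% ####################
\section{Arbitrary Targets}
\label{sect:targets}
% ####################

The previous section used that the factor $q+\frac12$ in~\eqref{eqn:dictionary} never
vanishes. For a prescribed target this factor is $q$, and a jump could land on the excluded
value $q=0$. We avoid this by choosing $M\equiv1$ instead of $M\equiv0$ modulo $Q^2$. We also
choose $M$ so that the jump $(M-1)\gamma_i$ of the target almost closes up modulo~$Q$.

Fix a deep target $\gamma$. The quantity that is almost preserved is the following variant
of the gap:
\[
\mu(\alpha):=\inf_{q\in\ZZ\setminus\{0\}}\ \left(|q|-\tfrac12\right)\prod_{i=1}^d\|q\alpha_i-\gamma_i\|
\ \leq\ \gap(\alpha,\gamma).
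\]

\begin{proposition}\label{prop:step}
Let $\alpha\in\QQ^d$ and $0<\nu\leq3^{-d-1}$ with $\mu(\alpha)\geq\nu$. Let $0<\eta<1$ and
$i\in\{1,\dots,d\}$. Then there are arbitrarily large integers $M$ with
\[
\mu\big(\alpha+\tfrac1M\,\be_i\big)\ \geq\ (1-\eta)^2\nu .
\]
\end{proposition}

\begin{proof}
We may assume that $i=1$. Let $Q$ be a positive integer with $Q\alpha\in\ZZ^d$, and put
\[
s(q):=\|q\alpha_1-\gamma_1\|,\qquad z(q):=\prod_{l=2}^d\|q\alpha_l-\gamma_l\|,\qquad
\rho:=\frac\nu Q\,.
\]
The functions $s$ and $z$ have period~$Q$. Applying $\mu(\alpha)\geq\nu$ to
$q=1,\dots,Q$, we find that
\begin{equation}\label{eqn:rho}
s(q)\ \geq\ s(q)z(q)\ \geq\ \rho\qquad\text{for all }q\in\ZZ .
\end{equation}
By Dirichlet's theorem there are arbitrarily large integers $a$ with
$\|aQ\gamma_1\|\leq\eta\rho/Q$. We take $M:=1+aQ^2$ for any such $a$ that satisfies
\begin{equation}\label{eqn:Mlarge}
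\eta\rho M\ \geq\ 4Q+1 .
\end{equation}

Fix integers $q\neq0$ and $p$, and write
\[
y:=q\alpha_1-\gamma_1-p,\qquad w:=q+My,\qquad s:=s(q),\qquad z:=z(q).
\]
Since $q(\alpha_1+1/M)-\gamma_1-p=w/M$, we have to show that
\[
F:=\left(|q|-\tfrac12\right)\frac{|w|}{M}\,z\ \geq\ (1-\eta)^2\nu .
\]
We have $|y|\geq s\geq\rho$ and $|q|+|w|\geq M|y|$. By~\eqref{eqn:Mlarge}, we also have
$4Q+1\leq\eta M|y|$. There are three cases.

\emph{Case 1: $|q|\geq4Q$ and $|w|\geq4Q$.}
One of $|q|,|w|$ is at least $M|y|/2$, and $|q|-\frac12\geq|q|/2$. Hence
$F\geq Q|y|z\geq\nu$ by~\eqref{eqn:rho}.

\emph{Case 2: $|q|<4Q$.}
Here $|w|\geq M|y|-4Q\geq(1-\eta)M|y|$, and so
$F\geq(1-\eta)(|q|-\frac12)sz\geq(1-\eta)\nu$.

\emph{Case 3: $|w|<4Q$.}
Here $|q|-\frac12\geq M|y|-4Q-\frac12\geq(1-\eta)M|y|$, and so
\begin{equation}\label{eqn:case3}
F\ \geq\ (1-\eta)\,|y|\,|w|\,z .
\end{equation}
By the choice of $a$,
\[
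(M-1)y=aQ^2(q\alpha_1-p)-Q\cdot aQ\gamma_1=Qt+e\qquad\text{with }t\in\ZZ
\text{ and }|e|\leq\eta\rho .
\]
We jump from $q$ to $q':=q+Qt$ and put $y':=y+q'$. Then $s(q')=s$, $z(q')=z$, and
$w=y'+e$. Moreover $\|y'\|=\|y\|=s\geq\rho$, so that $|w|\geq(1-\eta)|y'|$. In view
of~\eqref{eqn:case3}, it remains to prove that $|y|\,|y'|\,z\geq\nu$.

If $q'=0$, then $s=\|\gamma_1\|$ and $z=\prod_{l\geq2}\|\gamma_l\|$. As $\gamma$ is deep,
$|y|\,|y'|\,z\geq s^2z\geq3^{-d-1}\geq\nu$.

If $q'\neq0$, we use $(|y|-s)(|y'|-s)\geq0$, $|y|+|y'|\geq|q'|$, and $s\leq\frac12$ to get
\[
|y|\,|y'|\ \geq\ s\,(|y|+|y'|-s)\ \geq\ s\left(|q'|-\tfrac12\right).
\]
Therefore $|y|\,|y'|\,z\geq(|q'|-\frac12)\,s(q')\,z(q')\geq\mu(\alpha)\geq\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\gamma$ be deep. We start from $\beta^{(0)}=\bzero$, which satisfies
$\mu(\beta^{(0)})\geq\frac12\,3^{-d}\geq3^{-d-1}$. For $j\geq1$, let $i_j\in\{1,\dots,d\}$ be
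congruent to $j$ modulo~$d$, and let $\eta_j=2^{-j-3}$. Proposition~\ref{prop:step} provides
vectors $\beta^{(j)}=\beta^{(j-1)}+\frac{1}{M_j}\be_{i_j}$ with
\[
\mu(\beta^{(j)})\ \geq\ 3^{-d-1}\prod_{l=1}^j(1-\eta_l)^2\ \geq\ \tfrac34\cdot3^{-d-1} .
\]
Since each $M_j$ can be taken arbitrarily large, we may assume that $M_1\geq2$ and
$M_{j+1}\geq2Q_j^{\,j}$, where $Q_j=M_1\cdots M_j$. By Corollary~\ref{cor:independence} with
$m=1$, the limit $\beta=\lim\beta^{(j)}$ has algebraically independent coordinates. Passing
to the limit for each fixed $q$ gives $\gap(\beta,\gamma)\geq\mu(\beta)\geq3^{-d}/4$.

Now let $\gamma\in(\RR\setminus\ZZ)^d$ be arbitrary. By~\eqref{eqn:rabbit}, there are
positive integers $J_i\leq2/(3\|\gamma_i\|)$ such that
$\gamma'=(J_1\gamma_1,\dots,J_d\gamma_d)$ is deep. Take $\beta$ as above for the target
$\gamma'$, and put $\alpha_i=\beta_i/J_i$. These numbers are algebraically independent, and
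Proposition~\ref{prop:scaling} yields
\[
\gap(\alpha,\gamma)\ \geq\ \frac{3^{-d}}4\prod_{i=1}^d\frac{3\|\gamma_i\|}{2}
=2^{-d-2}\prod_{i=1}^d\|\gamma_i\| .
\]

Finally, there are arbitrarily large integers $J$ with $J\gamma\in(\RR\setminus\ZZ)^d$: take
$J\equiv1$ modulo the denominators of the rational coordinates of~$\gamma$. For such a $J$,
choose $\beta$ with algebraically independent coordinates and $\gap(\beta,J\gamma)>0$. By
Proposition~\ref{prop:scaling}, all vectors $(\beta+\br)/J$ with $\br\in\ZZ^d$ have a positive
gap for the target~$\gamma$. This proves the density statement.
\end{proof}

\begin{remark}
For $d=2$, the lower bound in Theorem~\ref{thm:main} has to tend to zero as
$\gamma\to\bzero$, unless Littlewood's conjecture is false. Indeed, suppose that
$\gap(\alpha^{(j)},\gamma^{(j)})\geq c>0$ with $\gamma^{(j)}\to\bzero$. Then every
accumulation point $\alpha$ of the $\alpha^{(j)}$ modulo $\ZZ^2$ satisfies
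$\gap(\alpha,\bzero)\geq c$.
\end{remark}

% ####################
\section{Hausdorff Dimension and Diagonal Orbits}
\label{sect:dimension}
% ####################

We use the following standard estimate~\cite[Example~4.6]{falconer}. Let
$E_1\supseteq E_2\supseteq\cdots$ be finite unions of disjoint closed intervals whose maximal
length tends to zero. Suppose that each interval of $E_{j-1}$ contains at least $m_j\geq2$
intervals of $E_j$, and that these are separated by gaps of length at least
$\varepsilon_j$, where $0<\varepsilon_{j+1}<\varepsilon_j$. Then
\begin{equation}\label{eqn:falconer}
\dim_H\bigcap_jE_j\ \geq\ \liminf_{j\to\infty}\frac{\log(m_2\cdots m_{j-1})}{-\log(m_j\varepsilon_j)}\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:precise}\,(iii)]
Let $L_j=2^{3^{j+1}}$, so that $L_j=L_{j-1}^3$. We call a sequence $(M_j)$ \emph{admissible}
if $M_1=L_1$ and if, for $j\geq2$, the integer $M_j$ is a multiple of $2M_{j-1}^2$ in
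$[L_j,2L_j]$. Since $2M_{j-1}^2\leq8L_{j-1}^2$, there are at least $m_j:=L_{j-1}/8$ choices
for $M_j$ at each step. In the notation of Corollary~\ref{cor:series}, we have $a_1=256$ and
$a_j\geq L_{j-1}/8\geq64$ for $j\geq2$, so that $\prod_j(1-1/a_j)>0$. Let $A\subseteq\RR^d$ be
the set of vectors that Corollary~\ref{cor:series} assigns to admissible sequences. Every
$\alpha\in A$ is totally irrational and satisfies $\gap(\alpha,\gamma^\alpha)>0$.

The Lipschitz map $\alpha\mapsto\alpha_1+\dots+\alpha_d$ sends $A$ onto the set $E$ of all
sums $\sum_j1/M_j$ over admissible sequences. We have $E=\bigcap_jE_j$, where $E_j$ is the
union of the intervals
\[
\left[\sigma_j,\ \sigma_j+\frac{2}{L_{j+1}}\right],\qquad\sigma_j=\frac1{M_1}+\dots+\frac1{M_j}\,.
\]
These intervals are nested, because $1/L_j+2/L_{j+1}\leq2/L_j$. For fixed
$M_1,\dots,M_{j-1}$, two choices of $M_j$ give left endpoints at distance at least
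$2L_{j-1}^2/(2L_j)^2=\frac12L_{j-1}^{-4}$, while the intervals have length $2L_{j-1}^{-9}$.
So we may take $\varepsilon_j=\frac14L_{j-1}^{-4}$. Then
\[
\log_2(m_2\cdots m_{j-1})=\tfrac12\,3^j+O(j)\qquad\text{and}\qquad
-\log_2(m_j\varepsilon_j)=3^{j+1}+5 ,
\]
and~\eqref{eqn:falconer} gives $\dim_HA\geq\dim_HE\geq\frac16$.

As $A$ is bounded, every nonempty open set contains a copy $(A+\br)/J$ with $\br\in\ZZ^d$ and
a positive integer~$J$. Its elements $(\alpha+\br)/J$ are totally irrational, and by
Proposition~\ref{prop:scaling} they have a positive gap for the target $\gamma^\alpha/J$.
\end{proof}

The positive results of~\cite{shapira} come from the action of the group of positive
diagonal matrices on the space $\SL_n(\RR)/\SL_n(\ZZ)$ of unimodular lattices. Irregular
orbit closures of higher rank diagonal groups were found by Maucourant~\cite{maucourant} and
Shapira~\cite{shapira}. Theorem~\ref{thm:forms} shows that an orbit can fail to be dense even
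though the lattice satisfies no algebraic relation over~$\QQ$.

\begin{corollary}\label{cor:orbits}
Let $n\geq3$, and let $g$ be as in Theorem~\ref{thm:forms}\,(ii). Then the orbit of $g\ZZ^n$
under the positive diagonal matrices of determinant one is not dense in the space of
unimodular lattices.
\end{corollary}

\begin{proof}
Consider the unimodular lattices $\Lambda$ that have a coset of $2\Lambda$ in $\Lambda$ on
which $|x_1\cdots x_n|\geq1-\varepsilon$. They form an invariant set that contains $g\ZZ^n$.
This set is closed, because $\Lambda/2\Lambda$ is finite. It omits the unimodular dilate of
\[
\Lambda_0=\{\bv\in\ZZ^n:v_1+v_2+v_3\text{ is even}\}.
\]
Indeed, each $\bv\in\Lambda_0$ has an even entry among $v_1,v_2,v_3$, say $v_1$. Then
$\bv-v_1(\be_1+\be_2)$ lies in $\bv+2\Lambda_0$ and has first coordinate zero.
\end{proof}

% ####################
\section{Outlook and Questions}
\label{sect:outlook}
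% ####################

\subsection{Targets with an integer coordinate}

In the plane, Theorem~\ref{thm:main} covers every target off the two coordinate circles of
the torus $\RR^2/\ZZ^2$. The origin corresponds to Littlewood's conjecture, on which our
method says nothing. One intermediate case remains.

\begin{question}
Is there a totally irrational $\alpha\in\RR^2$ with $\gap(\alpha,(\gamma_1,0))>0$ for some
$\gamma_1\notin\ZZ$\,?
\end{question}

The second coordinate of such a vector would be badly approximable. Our construction starts
from rational vectors with a positive gap, and for these targets there are none.

\subsection{The size of the exceptional set}

The vectors on rational lines violate~\eqref{eqn:cassels} and form a set of dimension one.
We have no reason to believe that the bound $\frac16$ in Theorem~\ref{thm:precise} is sharp.

\begin{question}
What is the Hausdorff dimension of the set of totally irrational $\alpha\in\RR^2$ that
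violate~\eqref{eqn:cassels}\,?
\end{question}

\end{document}
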